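\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}

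\begin{document}

\title[Quadrics with many weights]{Counting integer points on quadrics with arbitrarily many weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-singular integral quadratic form in $n\ge5$ variables. We count solutions of $F(x)=N$ weighted by $a_1(L_1(x))\cdots a_k(L_k(x))$, where the $L_i$ are pairwise non-proportional linear forms, the $a_i$ are bounded, and $k$ is arbitrary. We obtain cancellation whenever $a_1$ has small Gowers norms and $F$ is non-singular on $L_1=0$. The same holds for $n=4$ if $F$ has a non-trivial rational zero on this hyperplane. This gives a form of Chowla's conjecture for products of linear forms on quadrics, including spheres and $SL_2(\Z)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L_1,\dots,L_k$ be pairwise non-proportional linear forms. When $x$ runs over all lattice points in a box, the average of $a_1(L_1(x))\cdots a_k(L_k(x))$ is controlled by the Gowers norms of any one of the bounded functions $a_i$. This is the generalised von Neumann theorem. It is the first step in the proof of Chowla's conjecture for products of linear forms by Green, Tao and Ziegler \cite{GT,GT2,GTZ}, and in its extension to aperiodic multiplicative functions by Frantzikinakis and Host \cite{FH}. Its proof depends on translating $x$, which is not possible when $x$ is confined to a curved hypersurface.

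Here we consider quadrics. Let $F\in\Z[x_1,\dots,x_n]$ be a non-singular quadratic form, let $w$ be a continuous function of compact support on $\R^n$, and put
\[
S(X)=\sum_{\substack{x\in\Z^n\\F(x)=N}}w\Big(\frac xX\Big)a_1(L_1(x))\cdots a_k(L_k(x)).
\]
For $n\ge4$ the natural size of the unweighted sum is $X^{n-2}(\log X)^\kappa$; see Heath-Brown \cite{HB}. Here and throughout, $\kappa=1$ if $n=4$, $N=0$ and $\det F$ is a square, and $\kappa=0$ otherwise.

Kumaraswamy \cite{K} treated diagonal forms with $n=4$, $N=0$ and one weight, given by the Hecke eigenvalues of a cusp form. He obtained a power saving and raised the question of two weights. Guria, Sharma and Singh \cite{GSS} recently dealt with one essentially arbitrary weight. With more variables the circle method allows a weight, even the von Mangoldt function, on every co-ordinate. This was done by Hua \cite{Hua} for five squares, by Zhao \cite{Z} for $n\ge9$, and by Green \cite{G} for generic forms with $n=8$. All of these results have $k\le n$. Over finite fields, Sun \cite{Su} has developed higher order Fourier analysis on spheres of large dimension. We know of no result for a general quadric of fixed dimension in which $k$ is unrestricted.

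For a finitely supported $g:\Z\to\mathbf C$ write $\Delta_hg(m)=g(m)\overline{g(m+h)}$ and
\[
\|g\|_{s,X}^{2^s}=X^{-s-1}\sum_{m,h_1,\dots,h_s\in\Z}\Delta_{h_1}\cdots\Delta_{h_s}g(m).
\]
A function $g$, which may depend on $X$, is called \emph{uniform} if $|g|\le1$, if it is supported on $|m|\ll X$, and if $\|g\|_{s,X}\to0$ as $X\to\infty$ for every $s\ge2$.

\begin{theorem}\label{thm5}
Let $F$ be a non-singular integral quadratic form in $n\ge5$ variables. Let $L_1,\dots,L_k$ be non-zero integral linear forms, with none of $L_2,\dots,L_k$ proportional to $L_1$. Suppose that the restriction of $F$ to $L_1=0$ is non-singular. If $a_1$ is uniform, then
\[
S(X)=o(X^{n-2}),
\]
uniformly in $N\in\Z$ and in the functions $a_2,\dots,a_k$ of modulus at most $1$.
\end{theorem}

\begin{theorem}\label{thm4}
Let $n=4$, and keep the other hypotheses of Theorem \ref{thm5}. Suppose also that the restriction of $F$ to $L_1=0$ has a non-trivial rational zero. Then for each fixed $N$ we have
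\[
S(X)=o(X^2(\log X)^\kappa),
\]
uniformly in $a_2,\dots,a_k$.
\end{theorem}

A multiplicative function is \emph{aperiodic} if it has mean zero on every arithmetic progression. We extend functions on $\mathbf N$ to even functions on $\Z$ vanishing at $0$. Let $\lambda(m)$ be the normalised Hecke eigenvalues of a holomorphic Hecke cusp form of full level.

\begin{corollary}\label{cor}
Theorems \ref{thm5} and \ref{thm4} hold when $a_1$ is any aperiodic multiplicative function of modulus at most $1$. This includes the M\"obius function, the Liouville function $(-1)^{\Omega(m)}$, and $\sgn\lambda(m)$.

If every $L_i$ satisfies the hypotheses made on $L_1$, then the $2^k$ sign patterns of $(\lambda(L_1(x)),\dots,\lambda(L_k(x)))$ occur equally often on $F(x)=N$, counted with the weight $w(x/X)$, up to an error $o(X^{n-2}(\log X)^\kappa)$. The same is true for the Liouville function.
\end{corollary}

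For example, taking $X=\sqrt N$, we find that for any pairwise non-proportional forms $L_i$,
\[
\sum_{x_1^2+\dots+x_5^2=N}(-1)^{\Omega(L_1(x)\cdots L_k(x))}=o(N^{3/2}).
\]
Similarly, if $A_1,\dots,A_k$ are pairwise non-proportional integral $2\times2$ matrices, not all singular, then
\[
\sum_{\gamma\in SL_2(\Z)}w\Big(\frac\gamma X\Big)(-1)^{\Omega(\tr(A_1\gamma)\cdots\tr(A_k\gamma))}=o(X^2).
\]
Theorem \ref{thm4} also applies to the Descartes form $2\sum x_i^2-(\sum x_i)^2$, which vanishes at $(0,0,1,1)$. Here the $L_i$ may be the curvatures of any finite number of circles in the Apollonian packing generated by $x$.

\begin{remark}
The non-singularity of the section cannot be omitted from Theorem \ref{thm4}. Consider $x_1x_2-x_3x_4=1$ with $w$ supported in $[1/2,2]^4$. Put the weight $m^{iT}$ on $x_1,x_2$ and $m^{-iT}$ on $x_3,x_4$, with $T=\log X$ and $X/2\le m\le 2X$. These weights are uniform, but their product is $1+o(1)$.
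\end{remark}

\begin{remark}
Our method needs bounded weights, and we obtain no rate of decay. It therefore neither counts primes nor recovers the power savings of \cite{K,GSS} for one weight. We expect that the rational zero in Theorem \ref{thm4} is unnecessary, but we have not been able to remove this hypothesis.
\end{remark}

We now describe the proofs. The weight $a_i(L_i(x))$ is unchanged by a rational rotation of a plane inside $L_i=0$, and a typical integer point stays integral under many such rotations. We use them to group the solutions into clusters of bounded size, on which each of $L_2,\dots,L_k$ takes few values. The product of the weights $a_2,\dots,a_k$ then has small entropy on a cluster, whatever the value of $k$. We choose the planes so that the values of $a_1(L_1(x))$ on a cluster behave like independent random variables, and a union bound gives cancellation. This last step is a finitary version of the disjointness of Bernoulli and zero entropy processes \cite{Fu}, familiar from the deduction of Sarnak's conjecture from Chowla's \cite{Sa}.

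When $n\ge5$ all the planes lie in one ternary subspace, and the clusters are pieces of the orbits that occur in Linnik's ergodic method (see \cite{EMV}). The denominators of our rotations are primes which split in the field attached to $L_i$ and are inert in the field attached to $L_1$. Independence is proved with a sieve majorant. When $n=4$ there is no room for this, and we use rotations that fix a common rational zero of $F$. To prove independence we then extract a small prime factor from one of the variables and treat the resulting residue classes as random. This idea comes from Tao's work \cite{T} on Chowla's conjecture. We replace his entropy decrement by a sampling argument of the kind introduced by Katz and Trevisan \cite{KT}; see also Bri\"et and Gopi \cite{BG}.

\subsection*{Notation}
Limits are taken as $X\to\infty$, and we pass to subsequences freely. The weights, and the integer $N$ when $n\ge5$, may depend on $X$. Implied constants may depend on the forms and on other data declared to be fixed. We write $|x|$ for the sup norm, $e(t)=e^{2\pi it}$, and $\E$ for a mean value. The least common denominator of a rational matrix $t$ is $\den t$. The congruence $t\equiv1\pmod q$ means that $(\den t,q)=1$ and that $q$ divides the matrix $(\den t)(t-1)$.

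Functions on $\Z$ are extended by zero to $\Q$. If $g$ is uniform then so is $m\mapsto g(m/c)$ for a fixed $c\in\mathbf N$, so we may always clear denominators from linear forms. A \emph{cell} is a set of the form
\[
\{x\in\Z^D:x\equiv x_0\ (\mathrm{mod}\ q),\ x/X\in\mathcal R\},
\]
where $q$, $x_0$ and the bounded Jordan measurable set $\mathcal R$ are fixed.

\section{Preliminaries}

\subsection{Gowers norms}
We need two standard consequences of the Cauchy--Schwarz inequality.

\begin{lemma}\label{box}
Fix non-zero $z_1,\dots,z_R\in\Z^D$. Suppose that $G:\Z^D\to\mathbf C$ is supported on $|x|\ll X$, and that $|G_j|\le1$ and $G_j(x+z_j)=G_j(x)$. Then
\[
\Big|X^{-D}\sum_xG(x)\prod_{j\le R}G_j(x)\Big|^{2^R}\ll X^{-D-R}\sum_{x\in\Z^D}\sum_{h\in\Z^R}\Delta_{h_1z_1}\cdots\Delta_{h_Rz_R}G(x).
\]
\end{lemma}

\begin{proof}
For each $j$ in turn, remove $G_j$ by applying Cauchy--Schwarz over the $O(X^{D-1})$ cosets of $\Z z_j$ which meet the support of $G$.
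\end{proof}

\begin{lemma}\label{gvn}
Fix $D\ge2$, $\psi\in C_c^\infty(\R^D)$, and non-zero integral linear forms $\ell_1,\dots,\ell_r$, with none of $\ell_2,\dots,\ell_r$ proportional to $\ell_1$. There is an $s$ such that
\[
X^{-D}\sum_{x\in\Z^D}\psi(x/X)e(\alpha\cdot x)\prod_{j\le r}g_j(\ell_j(x))\ll\|g_1\|_{s,X}
\]
whenever $\alpha\in\R^D$, $|g_j|\le1$, and $g_1$ is supported on $|m|\ll X$.
\end{lemma}

\begin{proof}
Adjoin $D$ independent forms which are not proportional to $\ell_1$. Every linear phase is a product of functions of these forms. Pass to $\Z/M\Z$, with $M$ a prime whose size is a large constant multiple of $X$, and expand $\psi$ in an absolutely convergent Fourier series. The bound is then the generalised von Neumann theorem for $\Z/M\Z$; see \cite[Appendix C]{GT}.
\end{proof}

\subsection{A sieve majorant}
The next lemma combines the Selberg sieve with Erd\H os's device \cite{Er} of discarding integers with a large smooth part. Related majorants were used by Matthiesen \cite{M}, and the expansion \eqref{expansion} follows Ramar\'e and Ruzsa \cite{RR}.

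Let $P$ be an integral polynomial of degree $1$ or $2$ in $D\ge2$ variables, with leading form $P_0$. Only its constant term may depend on $X$. Suppose that for $p\ge p_0$ the proportion $\theta_p$ of zeros of $P$ modulo $p$ satisfies $0<\theta_p\le1/2$ and $\theta_p=1/p+O(p^{-2})$. Let $\nu_p:(\Z/p\Z)^D\to[0,2]$ be equal to $1$ wherever $p\nmid P(x)$. Fix $R\ge2$ and $0<\delta\le\delta_0=2^{-R-3}$. Let $\cP$ be the set of primes in $[p_0,X^\delta]$, and put $\fS=\prod_{p\in\cP}\E\nu_p$.

\begin{lemma}\label{majorant}
There is a function $\nu\ge0$ on $\Z^D$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\nu(x)\ge\prod_{p\in\cP}\nu_p(x)$ whenever the primes of $\cP$ dividing $P(x)$ have product at most $X^{\delta_0}$.
\item[(b)] There is a constant $C$ such that $\sum_{x/X\in\mathcal R}\nu(x)\le(C\operatorname{vol}\mathcal R+o(1))\fS X^D$ for every bounded Jordan measurable $\mathcal R$.
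\item[(c)] Let $\ell_1,\dots,\ell_r$ be as in Lemma \ref{gvn}, with $r\le R$, and suppose that none of them divides $P_0$ over $\Q$. If $|g_j|\le1$, $g_1$ is uniform and $\cZ$ is a cell, then
\[
\sum_{x\in\cZ}\nu(x)\prod_jg_j(\ell_j(x))=o(\fS X^D).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The letters $d,e,f,q$ denote square-free products of primes of $\cP$, and quantities indexed by primes are extended multiplicatively. Let $\one_p$ be the indicator function of $p\mid P(x)$, and put
\[
b_p=\frac{\theta_p}{1-\theta_p},\qquad\beta_p=\frac{\theta_p-\one_p}{1-\theta_p},\qquad G_d=\sum_{\substack{q\le X^\delta\\(q,d)=1}}b_q.
\]
As usual in the Selberg sieve, $G_d\ge G_1\prod_{p\mid d}(1-\theta_p)$ and $G_1\gg\prod_{p\in\cP}(1-\theta_p)^{-1}$. Define
\[
\nu=\sum_{d\le X^{\delta_0}}\one_d\,\nu_d\Big(\frac1{G_d}\sum_{\substack{q\le X^\delta\\(q,d)=1}}\beta_q\Big)^2.
\]
If $d$ is the product of the primes of $\cP$ dividing $P(x)$, then the bracket equals $1$ at $x$. This gives (a).

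The function $\beta_p$ has mean zero, and $\beta_p^2=b_p+(b_p-1)\beta_p$. Hence the square of the bracket is a linear combination of the $\beta_f$ with $f\le X^{2\delta}$ and $(f,d)=1$, with coefficients of modulus at most $3^{\omega(f)}/G_d$. Write $\one_p\nu_p=m_p+\alpha_p$, where $m_p$ is constant and $\alpha_p$ has mean zero. We obtain
\begin{equation}\label{expansion}
\nu=\sum_{\substack{ef\le X^{3\delta_0}\\(e,f)=1}}c_{e,f}\,\alpha_e\beta_f,\qquad
|c_{e,f}|\le\frac{3^{\omega(ef)}}{G_1}\prod_{p\in\cP}\Big(1+\frac{m_p}{1-\theta_p}\Big)\ll3^{\omega(ef)}\fS,
\end{equation}
because $1-\theta_p+m_p=\E\nu_p$. For $\psi\in C_c^\infty(\R^D)$ it follows that
\[
\sum_x\psi(x/X)\nu(x)=c_{1,1}X^D\int\psi+o(\fS X^D),
\]
which gives (b).

In proving (c) we may, by (b), replace the indicator function of $\cZ$ by $\psi(x/X)e(\alpha\cdot x)$ with $\psi$ real and smooth. By adding trivial weights we may take $r=R$. Fix a large $W$. The terms of \eqref{expansion} with $ef\le W$ have fixed periods, so they contribute $o(\fS X^D)$ by Lemma \ref{gvn}.

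Let $\nu'$ be the sum of the remaining terms. Choose $z_j\in\Z^D$ with $\ell_j(z_j)=0$ and $P_0(z_j)\ne0$. Apply Lemma \ref{box} with $G(x)=\psi(x/X)e(\alpha\cdot x)\nu'(x)$. The phase disappears since $R\ge2$. We are left with a smoothly weighted average over $(x,h)$ of
\[
\prod_{\epsilon\in\{0,1\}^R}\nu'(x_\epsilon),\qquad x_\epsilon=x+\sum_j\epsilon_jh_jz_j.
\]
Expand this using \eqref{expansion}. There are at most $X^{3/8+o(1)}$ terms, each of period at most $X^{3/8}$. Replacing every term by its mean therefore causes an error $o(\fS^{2^R})$.

Each mean is a product over primes, and it vanishes if some prime occurs at only one vertex $\epsilon$. For $\epsilon\ne\epsilon'$, the proportion of $(x,h)$ with $p\mid P(x_\epsilon)$ and $p\mid P(x_{\epsilon'})$ is $O(p^{-2})$. Indeed, if $p\nmid P_0(z_j)$ then $P$ has at most two zeros modulo $p$ on any line with direction $z_j$. Since $|\alpha_p|,|\beta_p|\ll\one_p+1/p$, a prime occurring at two or more vertices contributes a factor $O(p^{-2})$. For some constant $C'$, the total is thus
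\[
\ll\fS^{2^R}\sum_{q>W}\frac{C'^{\omega(q)}}{q^2}\ll\fS^{2^R}W^{-1/2}.
\]
As $W$ is arbitrary, (c) follows.
\end{proof}

\subsection{Rational rotations}
Let $Q$ be a non-singular integral quadratic form in $D$ variables, and let $U\subset\Q^D$ be a non-degenerate plane. Up to scaling, $(U,Q)$ is isometric to $(K,\Nm)$, where $K=\Q[T]/(T^2+\det U)$ is a quadratic field or $\Q\times\Q$. Let $y_U\in K$ be the orthogonal projection of $y$ to $U$. The group $T_U$ of elements of norm $1$ acts by multiplication on $U$ and trivially on $U^\perp$, and we regard it as a group of matrices.

Fix $\eta'>0$ and an integer $q_0\ge3$. We require $q_0$ to be divisible by the finitely many primes at which $K$ ramifies, or at which $\Z_p^D$ is not the sum of $\mathcal O_K\otimes\Z_p$ and a lattice in $U^\perp\otimes\Q_p$. Let $\cS$ be a finite set of primes which split in $K$ and do not divide $q_0$, and let $\Pi$ be their product.

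\begin{lemma}\label{rot}
There are finite sets $\cC(y)\subset T_U$, for $y\in\Z^D$, which contain $1$, depend only on $y$ modulo $\Pi^2$, and have the following properties.
\begin{enumerate}
\item[(a)] Every $t\in\cC(y)$ satisfies $ty\in\Z^D$, $\cC(ty)=\cC(y)t^{-1}$ and
\begin{equation}\label{near}
\|t^{\pm1}-1\|\le\eta',\qquad t\equiv1\ (\mathrm{mod}\ q_0),\qquad\den t\mid\Pi.
\end{equation}
\item[(b)] Let the residues of $y$ modulo $p^2$, for $p\in\cS$, be random and independent. Suppose that the event
\begin{equation}\label{event}
\mathfrak p\mid y_U,\qquad p\,\|\,\Nm y_U
\end{equation}
has the same probability $1/p+O(p^{-2})$ for both prime ideals $\mathfrak p$ above $p$. If $K=\Q\times\Q$, suppose also that $\sum_{p\in\cS}1/p\ge\frac9{10}\log\log\max\cS$. Then $|\cC(y)|\to\infty$ in probability as $\sum_{p\in\cS}1/p\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\mid\Pi$. Two ideals of norm $a$ in the same narrow ray class modulo a high power of $q_0$ differ by a totally positive $t\in T_U$ with $t\equiv1\pmod{q_0}$. If $K$ is a field, multiplication by a unit of the same kind puts $t$ in a fixed compact set. If $K=\Q\times\Q$, then $t=(\tau,1/\tau)$ with $|\log\tau|\le\log a$.

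Cut these ranges into short pieces. This partitions the $2^{\omega(a)}$ ideals of norm $a$ into blocks $\{t_j\mathfrak a_0\}$ in which all ratios $t_i/t_j$ satisfy \eqref{near}. The number of blocks is $O(1)$ if $K$ is a field, and $O(\log2a)$ otherwise.

Let $\mathfrak a(y)$ be the product of the ideals $\mathfrak p\mid\Pi$ satisfying \eqref{event}. If $\mathfrak a(y)=t_j\mathfrak a_0$, let $\cC(y)$ consist of the ratios $t_i/t_j$ from its block. For such a ratio $t$, the vector $ty$ is integral at every prime and $\mathfrak a(ty)=t\,\mathfrak a(y)$. This gives (a).

In (b), given its norm $a$, the ideal $\mathfrak a(y)$ is uniformly distributed. The conditional probability that $|\cC(y)|<J$ is therefore at most $J2^{-\omega(a)}$ times the number of blocks. By Chebyshev's inequality, $\omega(a)\sim2\sum_{p\in\cS}1/p$ in probability. Since $\E\log a\ll\log\max\cS$ and $\frac95\log2>1$, the claim follows.
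\end{proof}

\section{Setting up the entropy method}

\subsection{First reductions}\label{reductions}
By adding forms with trivial weights, we assume from now on that $L_2,\dots,L_k$ span the space of linear forms. Any phase $e(\alpha\cdot x)$ can then be absorbed into $a_2,\dots,a_k$.

On a fixed box, $w$ is a uniform limit of trigonometric polynomials. The indicator function of a sublattice of finite index is a linear combination of characters. We may therefore replace $\Z^n$ by any finer rational lattice. We may also replace $w(x/X)$ by the indicator function of any set $\cX$ of $O(X^{n-2}(\log X)^\kappa)$ solutions, all of size $O(X)$, which contains the solutions in its support.

Finally, by multilinearity, we may assume that $a_1$ is real and that $a_i(L_i(x))\in\{\pm1\}$ on $\cX$ for $i\ge2$.

\subsection{A criterion for cancellation}
For each $X$, let $\cX\subset\Z^D$ be a finite set carrying a measure $\mu$ of mass at most $C$, and let $f:\cX\to[-1,1]$. Fix finite sets $\cT_2,\dots,\cT_k\subset GL_D(\Q)$, each closed under inversion, and let $\cT$ be their union.

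Suppose that at each $x\in\cX$ certain elements of $\cT$ are declared \emph{legal}. If $t$ is legal at $x$, we require that $tx\in\cX$, that $\mu(tx)=\mu(x)$, and that $t^{-1}$ is legal at $tx$. A word $t_j\cdots t_1$ is legal at $x$ if each $t_l$ is legal at $t_{l-1}\cdots t_1x$. Let $B_r(x)$ be the set of matrices represented by words of length at most $r$ that are legal at $x$. The \emph{$r$-type} of $x$ is the set of these words, and we identify a type with the set of points having it.

\begin{proposition}\label{entropy}
Let $0<\eta<1$, and assume the following.
\begin{enumerate}
\item[(H1)] There is a constant $C_1$ such that $|B_r(x)|\le C_1r^{C_1}$ for all $X$, $x$ and $r\ge1$.
\item[(H2)] For each $i$, the set of $x$ at which fewer than $1/\eta$ elements of $\cT_i$ are legal has measure at most $\eta+o(1)$.
\item[(H3)] For each $r$, each $r$-type $\tau$, and each non-empty subset $A$ of the corresponding set $B_r$, we have $\int_\tau\prod_{\gamma\in A}f(\gamma x)\,d\mu\to0$.
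\end{enumerate}
Let $G_i:\cX\to\{\pm1\}$ satisfy $G_i(tx)=G_i(x)$ whenever $t\in\cT_i$ is legal at $x$. Then
\[
\limsup_{X\to\infty}\Big|\int fG_2\cdots G_k\,d\mu\Big|\ll\eta^{1/2},
\]
where the implied constant depends only on $k$ and $C$.
\end{proposition}

\begin{proof}
By (H1) and telescoping,
\[
\sum_{r\le R}\int\log\frac{|B_{r+1}|}{|B_{r-1}|}\,d\mu\le\eta R
\]
for a suitable fixed $R$. After passing to a subsequence, there is thus a fixed $r\ge1$ with
\begin{equation}\label{folner}
\int\Big(1-\frac{|B_{r-1}|}{|B_{r+1}|}\Big)d\mu\le\eta.
\end{equation}
The involution $(x,\gamma)\mapsto(\gamma x,\gamma^{-1})$ shows that, for any $j$ and any function $\phi$ on $\cX$,
\begin{equation}\label{transport}
\int\sum_{\gamma\in B_j(x)}\phi(\gamma x)\,d\mu=\int|B_j(x)|\phi(x)\,d\mu.
\end{equation}

We construct clusters by a random ordering, as in \cite{CKR}. Order uniformly at random the matrices which are products of at most $2r$ elements of $\cT$, and set
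\[
\Phi(x)=\{\gamma\in B_r(x):1\text{ is the first element of }B_r(\gamma x)\gamma\}.
\]
A given $\gamma\in B_r(x)$ lies in $\Phi(x)$ with probability $1/|B_r(\gamma x)|$. By \eqref{transport},
\begin{equation}\label{cover}
\E\int\sum_{\gamma\in\Phi(x)}\phi(\gamma x)\,d\mu=\int\phi\,d\mu.
\end{equation}
Call $\gamma\in\Phi(x)$ \emph{inner} if $\gamma\in B_{r-1}(x)$ and $1$ is the first element of $B_{r+1}(\gamma x)\gamma$. In that case $t\gamma\in\Phi(x)$ for every $t$ which is legal at $\gamma x$. By \eqref{folner}, \eqref{transport} and \eqref{cover}, the expected integral of the number of elements that are not inner is at most $\eta$.

For each $i$, form a graph on $\Phi(x)$ by joining $\gamma$ to $t\gamma$ whenever $t\in\cT_i$ is legal at $\gamma x$. Let $n_i(x)$ be its number of components, and put $n_*=n_2+\dots+n_k$. If $\gamma$ is inner and $\gamma x$ lies outside the exceptional set in (H2), then the component of $\gamma$ has at least $1/\eta$ elements. Hence \eqref{cover} gives
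\begin{equation}\label{few}
\E\int n_*\,d\mu\le k(C+2)\eta+o(1).
\end{equation}

Now fix the ordering and a $2r$-type $\tau$. The set $\Phi$ and its graphs are constant on $\tau$, and $G_i(\gamma x)$ is constant on each component of the $i$th graph. So the vector $(G_2\cdots G_k(\gamma x))_{\gamma\in\Phi}$ lies in a set $\mathcal E=-\mathcal E$ of at most $2^{n_*}$ sign vectors, which is independent of $x\in\tau$. Put
\[
M(x)=\max_{\epsilon\in\mathcal E}\sum_{\gamma\in\Phi}\epsilon_\gamma f(\gamma x).
\]
Let $\theta>0$. We have $e^{\theta u}\le\cosh\theta+u\sinh\theta$ for $|u|\le1$. Expanding the product below and applying (H3), we get
\begin{align*}
\int_\tau e^{\theta M}d\mu&\le\sum_{\epsilon\in\mathcal E}\int_\tau\prod_{\gamma\in\Phi}\big(\cosh\theta+\epsilon_\gamma f(\gamma x)\sinh\theta\big)d\mu\\
&\le e^{n_*+\theta^2|\Phi|/2}\mu(\tau)+o(1).
\end{align*}
Since $u\le e^u-1$, it follows that $\int_\tau(\theta M-n_*-\theta^2|\Phi|/2)\,d\mu\le o(1)$. Sum over the finitely many types and average over the orderings. By \eqref{cover} and \eqref{few},
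\[
\Big|\int fG_2\cdots G_k\,d\mu\Big|\le\E\int M\,d\mu\le\frac{k(C+2)\eta}\theta+\frac{C\theta}2+o(1).
\]
It remains to take $\theta=\eta^{1/2}$.
\end{proof}

\section{Estimates in five or more variables}

\subsection{A ternary subspace}
Write $F(x)=\langle x,x\rangle$ and $L_i(x)=\langle l_i,x\rangle$. The hypothesis on $L_1$ says that $F(l_1)\ne0$.

\begin{lemma}\label{subspace}
There is a non-degenerate rational subspace $V$ of dimension $3$, containing $l_1$, such that $V^\perp$ contains an anisotropic plane and each $U_i=V\cap\ker L_i$ is a non-degenerate plane. Moreover, if $K_i$ is the algebra attached to $U_i$, then $K_1$ is an imaginary quadratic field, and $K_2,\dots,K_k$ are fields different from $K_1$.
\end{lemma}

\begin{proof}
Let $W=l_1^\perp$, which is non-degenerate of dimension at least $4$. We take $V=\Q l_1\oplus U_1$ for a plane $U_1\subset W$. By weak approximation on the Grassmannian, we may impose non-empty open conditions on $U_1$ at finitely many places. At the real place we ask that $U_1$ be definite.

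There are infinitely many primes $p$ for which $W\otimes\Q_p$ contains an orthogonal sum $H\oplus H'$ of hyperbolic planes. Choose distinct large primes $p_1,\dots,p_k$ of this kind. The space $H\oplus H'$ is also an orthogonal sum of two anisotropic planes, and at $p_1$ we take $U_1$ close to one of them. Then $V^\perp$ contains an anisotropic plane over $\Q_{p_1}$, and hence one over $\Q$.

For $i\ge2$ write $l_i=\alpha l_1+l$ with $0\ne l\in W$. By Witt's theorem we may choose $H$ and $H'$ over $\Q_{p_i}$ so that $l$ is the sum of non-zero vectors $h\in H$ and $h'\in H'$ with $F(h)=p_i-\alpha^2F(l_1)$. At $p_i$ we take $U_1$ close to $H$. The value of $F$ at the projection of $l_i$ to $V$ is then exactly divisible by $p_i$. So $U_i$ is non-degenerate, and $p_i$ ramifies in $K_i$ while it splits in $K_1$.
\end{proof}

Choose orthogonal bases, refine the lattice as in \S\ref{reductions}, and rescale $F$ and $N$. We may then suppose that $F$ is diagonal, and that $x=(y,z)$, where $y\in\Z^3$ gives the co-ordinates on $V$. We may also suppose that the binary form $Q'(x_{n-1},x_n)$ made up of the last two terms of $F$ is anisotropic. Let $Q(y)$ be the restriction of $F$ to $V$. Note that $L_1$ depends only on $y$.

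\subsection{Local distribution}
Let $\mu$ give mass $X^{2-n}$ to every integer solution of $F(x)=N$. In what follows $x/X$ is confined to a fixed box, so we may assume that $N\ll X^2$. Pass to a subsequence on which $N/X^2\to N_\infty$ in $\R$, and $N\to N_p$ in every $\Z_p$.

\begin{lemma}\label{circle}
The image of $\mu$ under $x\mapsto(x/X,x)\in\R^n\times\prod_p\Z_p^n$ converges weakly to the product of the local density measures on the quadrics $F=N_\infty$ and $F=N_p$. This product is finite, and each factor gives no mass to a proper algebraic subset of its quadric. Furthermore, there is a $c>0$ such that
\begin{equation}\label{level}
\mu(p^j\mid Q')\ll p^{-j}\qquad(p\le X^c,\ j=1,2),
\end{equation}
and the points with $Q'\ne0$ and $p^2\mid Q'$ for some $p>X^c$ have measure $o(1)$.
\end{lemma}

\begin{proof}
The first assertion is the classical Hardy--Littlewood formula for a diagonal quadratic form in at least five variables (see \cite[Chapter 8]{Da}), with the variables restricted to intervals and to residue classes modulo $q$. These restrictions change the estimates on the major and minor arcs by at most a fixed power of $q$. So the error term is $O(q^{O(1)}X^{n-2-c'})$ for some $c'>0$, uniformly in $N$.

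For large $p$, a non-singular form in $n-2\ge3$ variables represents every element of $\Z_p$ with density $1+O(1/p)$. The pairs $(x_{n-1},x_n)$ with $p^j\mid Q'$ have density $O(p^{-j})$ for $j=1,2$. This gives \eqref{level}. Finally, there are $O(X^{2+\ve}/p^2)$ pairs with $p^2\mid Q'\ne0$, and each has $O(X^{n-4+\ve})$ completions to a solution.
\end{proof}

The same fact about densities shows that, for any non-degenerate plane $U\subset V$ and large split $p$, the event \eqref{event} has probability $1/p+O(p^{-2})$ under the normalised local measure. A reflection in $U$ interchanges the two prime ideals. Thus Lemma \ref{rot}(b) applies to the limit of $\mu$.

\subsection{Correlations of linear forms on $V$}

\begin{proposition}\label{indep5}
Let $\ell_1,\dots,\ell_r$ be non-zero rational linear forms in $y$, with none of $\ell_2,\dots,\ell_r$ proportional to $\ell_1$. Let $\cZ\subset\Z^3$ be a cell, and put $\phi(y)=\one_{\cZ}(y)\prod_ja_1(\ell_j(y))$. Then
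\[
\int_{|z|\le X}\phi(y)\,d\mu\to0.
\]
\end{proposition}

\begin{proof}
All integrals below are over $|z|\le X$ and $|y|\le CX$, with $C$ large in terms of $\cZ$. Let $\ve>0$. Put $x'=(x_1,\dots,x_{n-2})$ and $P(x')=N-F(x',0,0)$, so that our equation reads $Q'(x_{n-1},x_n)=P(x')$. Take $R=2r$ in Lemma \ref{majorant}.

By Lemma \ref{circle} we can choose $p_0$ large and then $\delta$ small so that, outside a set of measure at most $\ve+o(1)$, the following conditions hold:
\begin{enumerate}
\item[(i)] $|P|\ge X^2/p_0$;
\item[(ii)] $p^2\nmid P$ for $p\ge p_0$, and the part of $P$ composed of smaller primes is $O_\ve(1)$;
\item[(iii)] the primes $p\le X^\delta$ dividing $P$ have product at most $X^{\delta_0}$.
\end{enumerate}
Condition (iii) comes from Markov's inequality, since the logarithm of this product has integral $O(\delta\log X)$ by \eqref{level}.

Let $\chi$ be the character of the quadratic field attached to $Q'$, and let $\nu_p=1+\chi(p)$ when $p\mid P$. As $\chi$ is non-principal, $\fS\ll_\ve1$. An ideal of norm $\gg_\ve X^2$ has $O_\ve(1)$ generators whose conjugates are $O(X)$. Hence, under (i)--(iii), the number of pairs $(x_{n-1},x_n)$ completing $x'$ is
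\[
\ll_\ve\prod_{p\mid P,\ p\ge p_0}(1+\chi(p))\ll_\ve\nu(x'),
\]
because $P$ has $O(1/\delta)$ prime factors above $X^\delta$. For every function $0\le\Psi(y)\le1$ we deduce that
\begin{equation}\label{dominate}
\int\Psi\,d\mu\le\ve+C_\ve X^{2-n}\sum_{|x'|\le CX}\nu(x')\Psi(y)+o(1).
\end{equation}

Next choose $U\in\{U_1,U_2\}$ on which $\ell_1$ does not vanish identically. For $t,t'\in T_U$, the forms $\ell_1\circ t$ and $\ell_1\circ t'$ can be proportional only if $t=\pm t'$. Let $J$ be large in terms of $\ve$. Apply Lemma \ref{rot} with $\eta'=1$, taking $\cS$ so large that $|\cC(y)|\ge J$ outside a set of measure at most $\ve+o(1)$. The rotations preserve $F$ and $z$. So part (a) of that lemma gives
\[
\int\phi\,d\mu=\int\widetilde\phi\,d\mu,\qquad\widetilde\phi(y)=\frac1{|\cC(y)|}\sum_{t\in\cC(y)}\phi(ty).
\]

We use \eqref{dominate} with $\Psi=\widetilde\phi^{\,2}\one_{|\cC(y)|\ge J}$. Split $y$ into classes modulo $\Pi^2$ and expand the square. For each $t'$, all but at most $2r$ choices of $t$ have the property that $\ell_1\circ t$ is proportional to no other form occurring in $\phi(ty)\phi(t'y)$. These terms contribute $o(1)$ by Lemma \ref{majorant}(c), since $P_0$ is irreducible. The remaining terms contribute $O_\ve(1/J)$ by Lemma \ref{majorant}(b). Thus $\int\Psi\,d\mu\le2\ve+o(1)$, and Cauchy--Schwarz gives $\limsup|\int\phi\,d\mu|\ll\ve^{1/2}$.
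\end{proof}

\section{Estimates in four variables}

Fix $Q(v)=A_1v_1^2+A_2v_2^2$ with non-zero integer coefficients, an integer $B$, and a positive integer $M$. Let $\chi$ be the character of $K=\Q[T]/(T^2+A_1A_2)$. In this section $\kappa=1$ if $B=0$ and $\chi$ is trivial, and $\kappa=0$ otherwise. Put $\cF=[-M/2,M/2)^2$ and
\begin{equation}\label{X4}
\cX=\{(m,v)\in\Z\times\Z^2:X<m\le2X,\ v\in m\cF,\ m\mid Q(v)-B\}.
\end{equation}
We give $\cX$ the uniform probability measure. If $\rho(m)$ is the number of roots of $Q(v)\equiv B\pmod m$, then $m$ occurs with probability $\rho(m)/Z(X)$, where $Z(X)=\sum_{X<m\le2X}\rho(m)$.

\subsection{Quadratic congruences}

\begin{lemma}\label{mean}
We have $Z(X)\sim cX^2(\log X)^\kappa$ with $c>0$. The probability that $p^j\,\|\,m$ is $O((j+1)p^{-j})$, uniformly in $p$ and $j$. For any fixed finite set of primes, the events $p\,\|\,m$ are asymptotically independent. Their limiting probabilities $\pi_p$ satisfy $\pi_p\asymp1/p$ for large $p$ with $\chi(p)=1$.
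\end{lemma}

\begin{proof}
We have $\rho(m)/m=\sum_{d\mid m}g(d)$, where
\[
g(d)=d^{-2}\sum_{\substack{a\bmod d\\(a,d)=1}}\ \sum_{v\bmod d}e\Big(\frac{a(Q(v)-B)}d\Big).
\]
Evaluating the Gauss sums gives $g(d)\ll1$. For large $p$ it also gives $g(p)=-\chi(p)/p$ if $B\ne0$, and $g(p)=\chi(p)(1-1/p)$ if $B=0$. So $\rho(m)/m$ is $1*h$ in the first case and $1*\chi*h$ in the second, with $\sum|h(d)|d^{-3/4}<\infty$.

The asymptotic formula follows, and $c>0$ because no Euler factor vanishes. The same argument applies to the integers coprime to a fixed modulus, with the corresponding Euler factors removed. This gives the independence, with $\pi_p=\rho(p)p^{-2}/\sum_{j\ge0}\rho(p^j)p^{-2j}$. The uniform bound follows from $\rho(p^j)\ll(j+1)p^j$.
\end{proof}

\begin{lemma}\label{equi}
Fix $D\ge1$. For all $m$ coprime to $D$ outside a set of probability $o(1)$, the conditional distribution of $(v/m,\,v\bmod D)$ given $m$ tends to the uniform distribution on $\cF\times(\Z/D\Z)^2$.
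\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R^2)$ and $a\in\{0,\dots,D-1\}^2$. By Poisson summation,
\[
\sum_{m\mid Q(v)-B}\psi\Big(\frac vm\Big)e\Big(\frac{a\cdot v}D\Big)=\sum_{h\in\Z^2}T_m(h)\,\widehat\psi\Big(\frac{Dh-am}D\Big),
\]
where $T_m(h)$ is the sum of $e(h\cdot v/m)$ over the roots $v$ modulo $m$. We have $Dh-am=0$ only if $a=h=0$, which gives the expected main term. It therefore suffices to show that $T_m(h)/\rho(m)\to0$ in probability when $Dh-am$ is a fixed non-zero vector. In this situation no large prime factor of $m$ divides $h$.

Let $p$ be large, with $\chi(p)=1$ and $p\nmid h$. Then $\rho(p)\ge p-1$. On the roots modulo $p$, the form $h\cdot v$ takes each non-zero value at most twice, and the value zero at most $\frac23\rho(p)$ times. Hence $|T_p(h)|\le(1-c)\rho(p)$ for an absolute $c>0$. By Lemma \ref{mean}, the number of such primes with $p\,\|\,m$ tends to infinity in probability. The Chinese remainder theorem completes the proof.
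\end{proof}

\subsection{Uniformity along short progressions}

\begin{lemma}\label{local}
Fix $s\ge2$ and a non-zero integral linear form $\ell(v)$ which does not divide $Q$ over $\Q$. There is a function $\omega_0(H)$, tending to $0$ as $H\to\infty$, such that for every fixed $H\ge1$ and every real uniform $g$ supported in $[-HX,HX]$,
\[
\limsup_{X\to\infty}\E\,\big\|a\mapsto g(\ell(v)+am)\big\|_{s,H}\le\omega_0(H).
\]
\end{lemma}

\begin{proof}
Let $\Psi(m,b)=\|a\mapsto g(b+am)\|_{s,H}^{2^s}$. This is non-negative, is $O_s(1)$, and has period $m$ in $b$. Let $\rho(m,b)$ count the roots modulo $m$ with $\ell(v)\equiv b$. By H\"older's inequality it is enough to bound
\begin{equation}\label{localsum}
\frac1{Z(X)}\sum_{X<m\le2X}\ \sum_{0\le b<m}\rho(m,b)\Psi(m,b).
\end{equation}
The function $\rho(m,b)$ is multiplicative in $m$, and $\rho(p,b)\le2$ for large $p$. Apply Lemma \ref{majorant} in the variables $(m,b)$, with $P=m$, $R=2^s$, and $\nu_p=\rho(p,b)$ when $p\mid m$. Then $\E\nu_p=1-1/p+\rho(p)/p^2$, so $\fS\ll_{p_0}(\log X)^\kappa$.

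Let $\ve>0$. By Lemma \ref{mean} we can choose $p_0$ and $\delta$, independently of $H$, so that $P=m$ satisfies conditions (ii) and (iii) from the proof of Proposition \ref{indep5} with probability at least $1-\ve$. For these $m$ we have $\rho(m,b)\ll_\ve\nu(m,b)$.

Now $\Psi(m,b)$ is $H^{-s-1}$ times a sum of $O(H^{s+1})$ products
\[
\prod_{\epsilon\in\{0,1\}^s}g\big(b+(a+\epsilon\cdot h)m\big).
\]
In all but $O(H^s)$ of these the integers $\epsilon\cdot h$ are distinct, and Lemma \ref{majorant}(c) applies. We bound the others by Lemma \ref{majorant}(b). The upper limit of \eqref{localsum} is therefore $O(\ve)+O_\ve(1/H)$.
\end{proof}

\subsection{A sampling lemma}
Fix $r$ and $C$, and let $I=\Z\cap[-CY,CY]$ with $Y\ge2$. We call a real multilinear form
\[
\Lambda(g)=\sum_{e\in I^r}\alpha_e\,g_1(e_1)\cdots g_r(e_r)
\]
\emph{spread} if $\sum_{e:\,e_j=a}|\alpha_e|\le C/Y$ for all $j$ and $a$. In particular $\sum_e|\alpha_e|\ll1$.

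\begin{lemma}\label{sampling}
Let $\Lambda_i$ be independent random spread forms, at most $Y$ in number. Then
\[
\E\sup_{g_j:I\to[-1,1]}\Big|\sum_i\big(\Lambda_i(g)-\E\Lambda_i(g)\big)\Big|\ll Y^{1-1/(2r+3)}.
\]
\end{lemma}

\begin{proof}
By symmetrisation it suffices to bound $\E\sup_g|\sum_i\epsilon_i\Lambda_i(g)|$, where the forms are fixed and the $\epsilon_i$ are independent random signs. By multilinearity we may take the $g_j$ to have values $\pm1$.

Put $\theta=Y^{-1/(r+1)}$. Given $g$, form $g'$ by independently replacing each value $g_j(a)$ by $g_j(a)/\theta$ with probability $\theta$, and by $0$ otherwise. Then $\Lambda_i(g')$ has mean $\Lambda_i(g)$. Two of its terms are independent unless they share a variable, so its variance is $O(\theta^{-r}/Y)=O(\theta)$. By Markov's inequality, some $g'$ has $O(\theta Y)$ non-zero values and satisfies
\[
\sum_i|\Lambda_i(g')-\Lambda_i(g)|^2\ll\theta Y.
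\]
Replacing $g$ by this $g'$ changes $\sum_i\epsilon_i\Lambda_i(g)$ by $O(\theta^{1/2}Y)$.

The number of $g'$ which arise is $\exp(O(\theta Y\log Y))$, and each has $\sum_i\Lambda_i(g')^2\ll Y$. By Hoeffding's inequality and a union bound, the expected maximum of $|\sum_i\epsilon_i\Lambda_i(g')|$ is $O(Y(\theta\log Y)^{1/2})$.
\end{proof}

\subsection{Correlations of linear forms in $m$ and $v$}

\begin{proposition}\label{indep4}
Let $\ell_1,\dots,\ell_r$ be non-zero integral linear forms in $v$. Suppose that none divides $Q$ over $\Q$, and that none of $\ell_2,\dots,\ell_r$ is proportional to $\ell_1$. Fix integers $c_j$, a real $\psi\in C_c^\infty(\R^2)$, and a function $\phi(m,v)$ of period $q$. If $g_j:\Z\to[-1,1]$ and $g_1$ is uniform, then
\[
\sum_{X<m\le2X}\ \sum_{m\mid Q(v)-B}\phi(m,v)\,\psi\Big(\frac vm\Big)\prod_{j\le r}g_j(\ell_j(v)+c_jm)=o(Z(X)).
\]
\end{proposition}

\begin{proof}
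Write the inner sum as $\rho(m)A(m)$, where $A(m)\ll1$. We must show that $\E A\to0$. Let $\cP$ be the set of primes $p\equiv1\pmod{4A_1A_2q}$ in $(Y_1,Y_2]$, where $Y_1<Y_2$ are large fixed powers of $2$. Put $\mathcal L=\sum_{p\in\cP}\pi_p$. By Lemma \ref{mean} and Cauchy--Schwarz,
\begin{equation}\label{TK}
\E A=\frac1{\mathcal L}\sum_{p\in\cP}\E(\one_{p\|m}A)+O(\mathcal L^{-1/2})+o(1).
\end{equation}
Let $\Sigma(Y)$ be the part of the sum over $p$ with $Y<p\le2Y$.

In $\Sigma(Y)$ write $m=pm_0$ with $p\nmid m_0$, and write $v=v_0+qm_0h$ with $v_0\in m_0[-q/2,q/2)^2$ and $h\in\Z^2$. Then $m_0\mid Q(v_0)-B$, and
\[
\phi(m,v)=\phi(m_0,v_0),\qquad\psi(v/m)=\psi(qh/p)+O(1/Y).
\]
Put $\widetilde g_j(a)=g_j(\ell_j(v_0)+am_0)$ and
\[
\Lambda_p(\widetilde g)=\frac1Y\sum_{\substack{h\in\Z^2\\p\mid Q(v_0+qm_0h)-B}}\psi\Big(\frac{qh}p\Big)\prod_j\widetilde g_j\big(q\ell_j(h)+c_jp\big).
\]
Along a line on which $\ell_j(h)$ is constant, the congruence is quadratic with non-zero leading coefficient modulo $p$. It therefore has $O(1)$ solutions with $|h|\ll Y$. Thus $\Lambda_p$ is spread and has $O(Y)$ terms.

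The pair $(m_0,v_0)$ lies in one of the two sets \eqref{X4} with $M=q$ and with $X$ replaced by $X'\in\{X/2Y,X/Y\}$. Let $\E'$ denote the mean over such a set. Since $Z(X')\ll Z(X)/Y^2$, we obtain
\[
\Sigma(Y)\ll\frac1Y\sum_{X'}\E'\Big|\sum_p\Lambda_p(\widetilde g)\Big|+\frac1Y.
\]
Here $p$ runs over the primes of $\cP\cap(Y,2Y]$ with $p\nmid m_0$ and $X<pm_0\le2X$.

Given $m_0$, the form $\Lambda_p$ depends only on $v_0$ modulo $p$. By Lemma \ref{equi}, these residues are asymptotically independent and uniformly distributed for almost all $m_0$. The functions $\widetilde g_j$ also depend on $v_0$, but Lemma \ref{sampling} is uniform in them. So, at a cost of $O(Y^{-1/(2r+3)})+o(1)$ in $\Sigma(Y)$, we may replace each $\Lambda_p$ by its mean
\[
\frac{\rho(p)}{p^2Y}\sum_{h\in\Z^2}\psi\Big(\frac{qh}p\Big)\prod_j\widetilde g_j\big(q\ell_j(h)+c_jp\big).
\]
By Lemma \ref{gvn} this is $O(\|\widetilde g_1\|_{s,Y})$, with $s$ independent of $Y$. We apply Lemma \ref{local} at the scale $X'$, with $H=CY$ for a suitable constant $C$. This gives
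\[
\limsup_{X\to\infty}|\Sigma(Y)|\ll Y^{-1/(2r+3)}+\omega_0(CY)\sum_{p\in\cP\cap(Y,2Y]}\frac1p.
\]
Summing over dyadic $Y$ in \eqref{TK}, we find that
\[
\limsup_{X\to\infty}|\E A|\ll\mathcal L^{-1/2}+\mathcal L^{-1}+\sup_{Y\ge Y_1}\omega_0(CY).
\]
Now let $Y_2\to\infty$, and then $Y_1\to\infty$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm5}}
We use the co-ordinates and the measure of Section 4. By \S\ref{reductions}, after multiplying $X$ by a constant, we may take
\[
\cX=\{x\in\Z^n:F(x)=N,\ |x|\le X\}.
\]
We shall apply Proposition \ref{entropy} with $f=a_1\circ L_1$, $G_i=a_i\circ L_i$ and an arbitrarily small $\eta$.

Choose $q_0$ to be admissible in Lemma \ref{rot} for all the planes $U_i$. By Lemma \ref{circle}, we may choose $\eta'$ so small that the points which a matrix with $\|t-1\|\le\eta'$ can move out of the box have measure at most $\eta/3+o(1)$.

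Let $i\ge2$. The primes which split in $K_i$ and are inert in $K_1$ have density $1/4$. We can thus choose a finite set $\cS_i$ of them, not dividing $q_0$, such that the sets $\cC(y)\subset T_{U_i}$ of Lemma \ref{rot} have at least $1/\eta$ elements outside a set of measure at most $\eta/3+o(1)$. Let $\cT_i$ be the union of these sets. It is finite and closed under inversion, and its elements preserve $Q(y)$, $z$ and $L_i(x)$.

Put $\cS=\bigcup\cS_i$. By Lemma \ref{circle} there is an integer $A$ such that
\begin{equation}\label{generic}
|Q(y)|\ge X^2/A,\qquad p^A\nmid Q(y)\quad(p\in\cS),
\end{equation}
outside a set of measure at most $\eta/3+o(1)$. Declare $t$ to be legal at $x\in\cX$ if \eqref{generic} holds and $tx\in\cX$. Then (H2) is satisfied. Let $\Gamma\subset SO(V)$ be the group generated by the $\cT_i$.

For (H3), we claim that the forms $L_1\circ\gamma$, with $\gamma\in\Gamma$, are pairwise non-proportional. It suffices to show that $\gamma l_1=\pm l_1$ implies $\gamma=1$. The sign must be positive, since $\gamma\equiv1\pmod{q_0}$. So $\gamma$ lies in $T_{U_1}\subset K_1$. It is integral at the primes outside $\cS$, because it preserves a lattice there. It is integral at the primes of $\cS$, because they are inert in $K_1$ and $\gamma$ has norm $1$. As $K_1$ is imaginary, $\gamma$ is a root of unity. A matrix of finite order which is congruent to $1$ modulo $q_0\ge3$ is the identity, and the claim is proved. A type is described by $|z|\le X$ together with the condition that $y$ lies in a finite disjoint union of cells. Hence (H3) follows from Proposition \ref{indep5}.

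It remains to check (H1), for which we may assume \eqref{generic}. The group $\Gamma$ is discrete in
\[
\mathbf G=SO(V\otimes\R)\times\prod_{p\in\cS}SO(V\otimes\Q_p).
\]
The vector $\widehat y=(y/X,y,\dots,y)$ lies in a fixed compact set $\mathcal K$ on which $Q$ is non-zero at every place. There is a compact set $E\subset\mathbf G$, containing $1$, such that any two points of $\mathcal K$ with the same values of $Q$ differ by an element of $E$. Indeed, at each place the map $(g,y)\mapsto(y,gy)$ is a submersion, and by Witt's theorem it is onto the variety $Q(y)=Q(y')\ne0$.

The stabiliser $H$ of $\widehat y$ in $\mathbf G$ is a product of special orthogonal groups of planes, so it is abelian. Let $E'$ be a fixed compact neighbourhood of $1$ containing $E^{-1}\cT E$, and put $H_0=H\cap E'$. Suppose that $\gamma=t_j\cdots t_1$ is legal at $x$. Choose $e_l\in E$ with $t_l\cdots t_1\widehat y=e_l\widehat y$, taking $e_0=1$. Then
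\[
\gamma=e_j(e_j^{-1}t_je_{j-1})\cdots(e_1^{-1}t_1e_0)\in EH_0^j.
\]
Cover $E'E'$ by a fixed number $C_2$ of sets $gO$, where $O$ is a neighbourhood of $1$ with $O^{-1}O\subset E'$. Each of these meets $H$ inside a single translate of $H_0$, so $H_0^2$ is covered by $C_2$ translates of $H_0$ in $H$. Since $H$ is abelian, $H_0^r$ is covered by at most $r^{C_2}$ sets $H_0h$. Thus $B_r(x)$ is covered by $r^{C_2}$ right translates of the compact set $EE'$. Each translate contains $O(1)$ elements of the discrete group $\Gamma$. This proves (H1), and the theorem follows on letting $\eta\to0$. \qed

\subsection{Proof of Theorem \ref{thm4}}
Let $x_0\ne0$ be a real zero of $F$. The form $\langle x_0,\cdot\rangle$ does not vanish identically on $\ker L_1$, because $F(l_1)\ne0$. The smooth conic $F=L_1=0$ has infinitely many rational points, so one of them, say $e$, satisfies $\langle x_0,e\rangle\ne0$ and $L_i(e)\ne0$ for all $i\ge2$. Complete $e$ to a hyperbolic plane inside $\ker L_1$. We obtain independent integral linear forms $m,u,v_1,v_2$, with $v_1=L_1$ and with $m$ proportional to $\langle e,\cdot\rangle$, in which our equation reads
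\[
Q(v)-mu=B.
\]
Here $Q=A_1v_1^2+A_2v_2^2$, and $B$ is $N$ times a non-zero constant. The vector $e$ spans the $u$-axis, and the two definitions of $\kappa$ agree.

Changing the signs of $m$ and $u$ if necessary, we may assume that $m(x_0)>0$. After multiplying $X$ by a constant, the solutions with $x/X$ near $x_0$ then lie in the set \eqref{X4}, provided that $M$ is large.

By compactness and Lemma \ref{mean}, there are $O(X^2(\log X)^\kappa)$ solutions with $X\le|x|\le2X$. The solutions with $|x|\le\ve X$ therefore number $O(\ve^2X^2(\log X)^\kappa)$. Using a partition of unity and \S\ref{reductions}, we see that it suffices to prove
\[
\E\,a_1(v_1)\prod_{i\ge2}a_i(L_i)\to0
\]
on the set \eqref{X4}. For $i\ge2$ the coefficient $\alpha_i$ of $u$ in $L_i$ is non-zero. Completing the square, we find $\xi_i\in\Q^2$ and $\beta_i\in\Q$ such that, on the quadric,
\begin{equation}\label{radial}
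mL_i=\alpha_iQ(v-m\xi_i)+\beta_im^2-\alpha_iB.
\end{equation}

Let $\eta>0$. We use Lemma \ref{rot} with $U=\Q^2$, choosing $q_0$ so that $M\mid q_0$ and $q_0\xi_i\in M\Z^2$ for all $i$. Let $\Pi$ be the product of the primes $p\le Y$ which split in $K$ and do not divide $q_0$. Let $\cT_i$ be the finite set of linear maps
\[
(m,v)\mapsto(m,v'),\qquad v'=m\xi_i+t(v-m\xi_i),
\]
where $t\in T_U$ satisfies \eqref{near}. Such a map is declared legal at $(m,v)\in\cX$ if $(\den t,m)=1$ and $v'\in\Z^2\cap m\cF$. Since $v'-tv=-m(t-1)\xi_i$, we then have
\begin{equation}\label{congruent}
v'\equiv tv\pmod{Mm}.
\end{equation}
In particular $(m,v')\in\cX$. By \eqref{radial}, legal maps from $\cT_i$ preserve $L_i$. We now verify the hypotheses of Proposition \ref{entropy} with $f=a_1(v_1)$.

Each $\gamma\in B_r(m,v)$ has the form $(m,v)\mapsto(m,tv+mc)$. By \eqref{congruent}, $tv+mc$ is the unique integer point of $m\cF$ congruent to $tv$ modulo $Mm$. So $t$ determines $\gamma$. As $T_U$ is abelian, this gives (H1).

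All the rotations $t$ which occur are congruent to $1$ modulo $q_0$, so no two of them differ by a sign. The forms $(tv)_1$ arising from distinct elements of $B_r(m,v)$ are therefore pairwise non-proportional. None of them divides $Q$, because $v_1$ does not. A type is a finite disjoint union of sets given by a fixed congruence condition on $(m,v)$ and the condition that $v/m$ lies in a fixed polygonal region. Lemma \ref{equi} allows us to smooth the second condition, and (H3) follows from Proposition \ref{indep4}.

For (H2), first choose $\eta'$ small. By Lemma \ref{equi}, the condition $v'\in m\cF$ then holds for all our maps, outside a set of probability at most $\eta/3+o(1)$. By Lemma \ref{mean}, we have $\sum_{p\mid m}1/p\ll1/\eta$ outside a set of probability $\eta/3$. For the remaining $m$, let $\cS$ be the set of primes dividing $\Pi$ but not $m$. The sum $\sum_{p\in\cS}1/p$ tends to infinity with $Y$, uniformly in these $m$, and it equals $\log\log Y+O_\eta(1)$ if $K=\Q\times\Q$.

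By Lemma \ref{equi}, the integer vector $y=q_0(v-m\xi_i)$ is asymptotically equidistributed modulo $\prod_{p\in\cS}p^2$ for almost all $m$. If $Y$ is large, Lemma \ref{rot} therefore gives $|\cC(y)|\ge1/\eta$ outside a further set of probability at most $\eta/3+o(1)$. For $t\in\cC(y)$, the denominator of $v'-v=(t-1)y/q_0$ divides both $q_0$ and $\den t$. So $v'$ is integral, and the map is legal. This proves (H2), and the theorem follows on letting $\eta\to0$. \qed

\subsection{Proof of Corollary \ref{cor}}
Frantzikinakis and Host \cite[Theorem 2.5]{FH} show that the $U^s$ norm on $[1,X]$ of an aperiodic multiplicative function of modulus at most $1$ tends to zero, for every $s\ge2$. The even extension of such a function, truncated to $[-CX,CX]$, is therefore uniform. For large $C$ the truncation does not affect $S(X)$. This proves the first assertion.

By Hal\'asz's theorem \cite[Proposition 2.4]{FH}, a multiplicative function $a$ with $|a|\le1$ is aperiodic if $\sum_p(1-\Re(a(p)\chi(p)p^{-it}))/p$ diverges for every Dirichlet character $\chi$ and every $t\in\R$. This is classical for the M\"obius and Liouville functions. Let $a=\sgn\lambda$, where $\lambda$ belongs to the cusp form $f$. Deligne's bound $|\lambda(p)|\le2$ shows that, for $\sigma>1$,
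\[
2\sum_p\frac{1-\Re(a(p)\chi(p)p^{-it})}{p^\sigma}\ge\frac12\sum_p\frac{\lambda(p)^2}{p^\sigma}-\log|L(\sigma+it,f\otimes\chi)|+O(1).
\]
As $\sigma\to1$, the sum on the right diverges by Rankin--Selberg theory, while the $L$-function stays bounded. So $\sgn\lambda$ is aperiodic.

Finally, let $a$ be $\sgn\lambda$ or the Liouville function. The indicator function of the sign pattern $(\epsilon_1,\dots,\epsilon_k)$ is
\[
2^{-k}\prod_{i\le k}\big(|a(L_i(x))|+\epsilon_ia(L_i(x))\big).
\]
On expanding the product, every term involving some $\epsilon_i$ is negligible by the first assertion. The remaining term does not depend on the pattern. \qed

\end{document}
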